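\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{booktabs}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}
\title[High rank over $S_d$-fields]{Elliptic curves with high rank over fields with Galois group $S_d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G05, 11G18, 11R45}

\begin{abstract}
We prove that every elliptic curve $E$ over $\Q$ has, for every large $d$, rank at least $c_E\,d^{1/3}$ over infinitely many fields of degree $d$ with Galois group $S_d$. With a smaller constant, depending on $\varepsilon$, there are $\gg X^{1/2-\varepsilon}$ such fields of discriminant up to $X$.

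This improves results of Lemke Oliver and Thorne, who obtained about $X^{1/4}$ fields in which the rank grows by at least $1$, and by at least $2$ if the parity conjecture holds. For $d\ge 67$ we remove that hypothesis for all $E$.
\end{abstract}

\maketitle

\section{Introduction}

Two methods are commonly used to produce number fields over which a given elliptic curve $E/\Q$ has high rank.

a) One collects quadratic twists of positive rank and passes to the compositum of the corresponding quadratic fields. See \cite{IL}, \cite[\S 12.4]{PPVW} and \cite{CL} for ranks as large as the degree obtained in this manner.

b) One evaluates a modular parametrization at a set of isogenous curves and uses the Galois action to separate the resulting points. Harris \cite{Ha} obtained in this way unbounded rank in towers of division fields, see also \cite{Wu}.

Both methods lead to fields with very special Galois groups. Here we ask for an \emph{$S_d$-field}, that is, a field of degree $d$ whose Galois closure has group $S_d$. Such a field has no subfields other than $\Q$ and itself, and for $d\geq3$ no nontrivial automorphisms. So new points can neither be collected from smaller fields nor be multiplied by conjugation. Let $\cN_E(d,r;X)$ be the number of isomorphism classes of $S_d$-fields $K$ with
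\[
|\disc K|\le X,\qquad \rk E(K)\ge \rk E(\Q)+r .
\]

For $d=2$, Gouv\^ea and Mazur \cite{GM} proved $\cN_E(2,2;X)\gg X^{1/2-\varepsilon}$ under the parity conjecture, and Stewart and Top \cite{ST} gave unconditional bounds with smaller exponents. For general $d$, Lemke Oliver and Thorne \cite{LT} proved $\cN_E(d,1;X)\gg X^{c_d-\varepsilon}$, where $c_d<1/4$ for $d\ge5$ and $c_d\to 1/4$. They obtained the same bound for $r=2$ only under the parity conjecture.

In this paper we show, without any conjecture, that $r$ can be taken as large as a power of $d$. Let $N$ be the conductor of $E$ and put $\psi(N)=N\prod_{\ell\mid N}(1+1/\ell)$, the product being over primes. Our results are the following.

\medskip
\noindent\textbf{(A)} \emph{For every $E/\Q$ and every $d\ge d_0(N)$ there are infinitely many $S_d$-fields $K$ with}
\[
\rk E(K)\ge \rk E(\Q)+\Bigl(\frac{d}{\psi(N)}\Bigr)^{1/3}.
\]

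\noindent\textbf{(B)} \emph{For every $E/\Q$, every $0<\varepsilon<1/2$ and every $d\ge d_0(N,\varepsilon)$,}
\[
\cN_E(d,r;X)\gg X^{1/2-\varepsilon}\qquad\text{\emph{with}}\quad r=\Bigl(\frac{\varepsilon d}{12\,\psi(N)}\Bigr)^{1/3}.
\]

\noindent\textbf{(C)} \emph{For every $E/\Q$ and every $d>20$,}
\[
\cN_E(d,2;X)\gg X^{\frac{d(d-20)}{2(d+12)^2}} .
\]
\emph{The exponent exceeds $1/4$ for $d\ge 67$ and tends to $1/2$.}
\medskip

The bounds hold for large $X$, with implied constants depending on $E$, $d$ and $\varepsilon$. We do not recover the conditional exponents of \cite{GM} and \cite{LT} in small degree, and we do not know whether the exponent $1/3$ is optimal.

The fields will be residue fields of points on a curve $C$ that has many independent maps to $E$. The degree $d$ has to exceed twice the genus of $C$, so the problem is to keep the genus small. A compositum of quadratic base changes, each carrying one new point, gives $r$ of order $\log d$, and this suffices for (C). The degeneracy maps $X_0(Nn)\to X_0(N)$ give one point for each divisor of $n$, which is still only $d^{o(1)}$. For (A) and (B) we use a $\Q$-form of the modular curve of $\Gamma_0(N)\cap\Gamma(p)$, whose genus is of order $p^3$. The form is chosen so that $(p+3)/2$ independent maps to $E$ are defined over $\Q$ and so that there are rational divisors of every degree.

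The points on this curve, and the use of the Steinberg representation to show their independence, are the generic version of those in \cite{Ha} and \cite{Wu}. Descending a projective level $p$ structure from $\Q(\sqrt{\pm p})$ to $\Q$ is an idea found in Shih \cite{Sh}. Our count of fields adapts a method of Ellenberg and Venkatesh \cite{EV}, which was applied to elliptic curves in \cite{LT} and to hyperelliptic curves in \cite{Ke}.

We begin with the models of the two kinds of curves. Next we explain how a curve gives rise to $S_d$-fields, and we count these fields. Then we find the independent points in each case, and we close with some numerical examples.

\section{The auxiliary curves}

All curves are smooth, projective and geometrically connected over $\Q$. For such a curve $C$ we put
\[
\rho(C)=\rk E(\Q(C))-\rk E(\Q).
\]

\subsection{Fibre products of double covers}\label{modelD}
Write $E$ as $y^2=f(x)$ with $f$ a monic cubic. For $r\ge2$ choose $c_1,\dots,c_r\in\Q$ such that the polynomials $f(x+c_i)$ are pairwise coprime. Let $D_r$ be the curve with function field $\Q(x,y_1,\dots,y_r)$, where
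\[
y_i^2=f(x+c_i),\qquad i=1,\dots,r .
\]
The right hand sides are independent modulo squares in $\overline{\Q}(x)$, so $D_r$ is geometrically connected and $x$ has degree $2^r$ on it. There are $3r+1$ branch points, all with ramification index $2$. Hence
\begin{equation}\label{genusD}
g(D_r)=1+3(r-1)2^{r-2}.
\end{equation}

\subsection{Twisted modular curves}\label{modelC}
Consider the elliptic curve
\[
\cE:\quad y^2+xy=x^3-\frac{36}{j-1728}\,x-\frac{1}{j-1728}
\]
over $\Q(j)$. It has invariant $j$ and good reduction outside $j=0,1728,\infty$. We use the following classical theorem, see \cite[\S1]{Ro}. For every $M$, the action on a basis $e_1,e_2$ of $\cE[M]$ identifies the Galois group of $\Q(j,\cE[M])/\Q(j)$ with $\GL_2(\Z/M\Z)$. The field of constants is $\Q(\zeta_M)$, and the group acts on it through the determinant.

Let $p\equiv3\pmod 4$ be a prime not dividing $N$, and take $M=Np$. The Galois group is then $\GL_2(\Z/N\Z)\times\GL_2(\F_p)$. Let $B$ be the upper triangular subgroup of the first factor, and put
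\[
H_p=\Bigl\{\begin{pmatrix}a&0\\0&\pm a\end{pmatrix}: a\in\F_p^*\Bigr\},\qquad H=B\times H_p .
\]
Since $-1$ is not a square modulo $p$, the determinant maps $H$ onto $(\Z/M\Z)^*$. So the fixed field of $H$ is the function field of a geometrically connected curve $C_p$ over $\Q$. The degree of $j$ on $C_p$ is the index of $H$, namely
\begin{equation}\label{degC}
m_p=\tfrac12\,\psi(N)\,p(p^2-1).
\end{equation}

We have $H_p\cap \SL_2(\F_p)=\{\pm1\}$, so $C_p(\C)$ is the modular curve of the group $\Gamma_0(N)\cap\pm\Gamma(p)$, which has no elliptic elements. The cusps are the orbits of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ on $\PP^1(\Z/N\Z)\times\PSL_2(\F_p)$. On the first factor the lengths of the orbits divide $N$, and on the second they all equal $p$. So there are $\nu(N)(p^2-1)/2$ cusps, where $\nu(N)$ is the number of cusps of $X_0(N)$. The Hurwitz formula gives
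\begin{equation}\label{genusC}
g(C_p)=1+\frac{m_p}{12}-\frac{\nu(N)(p^2-1)}{4},\qquad\text{hence}\quad 2g(C_p)+1<\frac{m_p}{6}.
\end{equation}

\section{Families of $S_d$-fields}

In this section $C$ is a curve of genus $g\ge1$ having a $\Q$-rational divisor of degree $1$, not necessarily effective. We fix $d\ge 2g+1$ and a line bundle $\cL$ of degree $d$ on $C$. We regard $W=H^0(C,\cL)$ as an affine space over $\Q$, of dimension $n=d+1-g$. For $h\in W$, $h\neq0$, let $K_h$ be the algebra of functions on the zero scheme of $h$. It has dimension $d$ over $\Q$.

We need four standard facts about thin sets in the sense of Serre.
\begin{itemize}
\item[(T1)] The Galois group of a finite Galois extension of $\Q(W)$ is preserved by specialization outside a thin subset of $W(\Q)$ (Hilbert, see \cite[\S3.3]{Se2}).
\item[(T2)] If $A$ is an abelian variety over $\Q(W)$, the specialization $A(\Q(W))\to A_h(\Q)$ is injective for $h$ outside a thin set (N\'eron, see \cite[\S11.1]{Se1}).
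\item[(T3)] If $K$ is a number field, a thin subset of $W(K)$ meets $W(\Q)$ in a thin set \cite[\S3.2]{Se2}.
\item[(T4)] If $\Omega\subset W(\Q)$ is thin, there is a finite set $S$ of primes such that $\Omega$ is not dense in $\prod_{\ell\in S}W(\Q_\ell)$ \cite[Theorem 3.5.3]{Se2}. In particular $\Omega\ne W(\Q)$.
\end{itemize}

\subsection{Infinitely many fields}\label{infinite}
\emph{For $h$ outside a thin set, $K_h$ is an $S_d$-field and}
\begin{equation}\label{gain}
\rk E(K_h)\ge\rk E(\Q)+\rho(C).
\end{equation}
\emph{These fields lie in infinitely many isomorphism classes.}

To prove this, note that $\cL$ is very ample. The variety
\[
I=\{(h,P)\in W\times C: h(P)=0\}
\]
is therefore a vector bundle over $C$. So it is geometrically irreducible and $\Q(I)$ contains $\Q(C)$. The extension $\Q(I)/\Q(W)$ has degree $d$. Its Galois closure has group $S_d$, because the monodromy group of the general hyperplane section of an irreducible complex projective curve is the full symmetric group \cite[Chapter III, \S1]{ACGH}. By (T1), $K_h$ is an $S_d$-field outside a thin set.

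Let $A$ be the Weil restriction of $E$ from $\Q(I)$ to $\Q(W)$. Then
\[
A(\Q(W))=E(\Q(I))\supset E(\Q(C)),
\]
and $A_h(\Q)=E(K_h)$ whenever $h$ has simple zeros. So (T2) gives \eqref{gain}.

Finally, fix a number field $K$. If $K_h\cong K$, then $h$ lies in the image of $I(K)$, which is thin in $W(K)$. By (T3) these $h$ form a thin subset of $W(\Q)$. Finitely many thin sets do not cover $W(\Q)$, so infinitely many fields occur.

\subsection{Counting the fields}\label{count}
\emph{Suppose that $C$ has a function $x\in\Q(C)$ of degree $m\geq1$ and that $d>2g+3m$. Then}
\begin{equation}\label{theta}
\cN_E(d,\rho(C);X)\gg X^{\theta},\qquad \theta=\frac{d\,(d-2g-3m)}{2\,(d+2g+m)^2}\ \ge\ \frac12-\frac{6g+5m}{2d}.
\end{equation}

The inequality for $\theta$ follows from $(1-a)(1+b)^{-2}\ge(1-a)(1-2b)\ge1-a-2b$, with $a=(2g+3m)/d$ and $b=(2g+m)/d$. For the first assertion we choose a box of sections depending on a parameter $T\ge1$, and we bound the discriminants and the number of repetitions. All constants below are independent of $T$ and of the section in the box.

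\subsubsection*{The box}
Let $F$ be the polar divisor of $x$. The vector bundle $x_*\cL$ on $\PP^1$ splits as $\bigoplus_{i=1}^m\cO(a_i)$. We have $a_i\ge0$, since $H^1(C,\cL(-F))=0$. Thus there are sections $w_1,\dots,w_m$ such that the $x^{k}w_i$ with $0\le k\le a_i$ form a basis of $W$, and those with $k<a_i$ vanish on $F$. In particular $\sum(a_i+1)=n$.

Let $\Omega$ be the union of the thin set of subsection \ref{infinite} and the proper closed set of sections vanishing at some pole of $x$. By (T4) and weak approximation there is an $h_0\in W(\Q)$ having a neighbourhood in $\prod_{\ell\in S}W(\Q_\ell)$ disjoint from $\Omega$. So there is an integer $Q\ge1$ such that none of the sections
\[
h=h_0+Q\sum_{i=1}^m\sum_{k=1}^{a_i}b_{ik}\,x^{a_i-k}w_i,\qquad b_{ik}\in\Z,
\]
belongs to $\Omega$. Our box is given by $|b_{ik}|\le T^k$. All these sections agree with $h_0$ on $F$, so no two are proportional and their divisors of zeros are distinct. By the Cauchy--Schwarz inequality and $n>d-g$,
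\[
\sum_{i=1}^m\frac{a_i(a_i+1)}2\ge\frac{n(n-m)}{2m}\ge\frac{d(d-2g-m)}{2m}.
\]
Hence the number of sections in the box is at least
\begin{equation}\label{box}
T^{\,d(d-2g-m)/(2m)} .
\end{equation}

\subsubsection*{The zeros}
We claim that there is an integer $c\ge1$ such that, for every $h$ in the box and every zero $P\in C(\C)$ of $h$,
\begin{equation}\label{zeros}
|x(P)|\ll T\quad\text{and}\quad c\,x(P)\ \text{is an algebraic integer}.
\end{equation}
The functions $v_i=x^{a_i}w_i/h_0$ are regular at the poles of $x$, so they are bounded where $|x|$ is large. We have
\[
h/h_0=1+Q\sum_{i,k}b_{ik}\,x^{-k}v_i ,
\]
and the second term has absolute value less than $1$ when $|x|\ge\kappa T$, for a large enough constant $\kappa$. This proves the first part.

For the second, take the determinant of the map $x_*\cO_C\to x_*\cL$ given by $h$. It is a section of $\cO(d)$, that is, a polynomial in $x$ of degree at most $d$, and it vanishes at $x(P)$. Its coefficients are fixed polynomials over $\Q$ in the integers $b_{ik}$, so they have bounded denominators. The coefficient of $x^d$ is the determinant on the fibre over $\infty$. It depends only on the restriction of $h$ to $F$, so it is the same nonzero number for all $h$. Clearing denominators, we get an integral polynomial with fixed leading coefficient $\pm c$, and \eqref{zeros} follows.

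\subsubsection*{The discriminant}
Let $Z$ be the divisor of zeros of $h$. For an integer $t\ge0$ let $\delta_t$ be the codimension of the image of the evaluation map $H^0(C,\cO(tF))\to K_h$. If $tm<d$ this map is injective, so $\delta_t\le d-tm+g$ by Riemann--Roch. If $tm\ge d$, then $\delta_t\le h^1(tF-Z)\le g$, and $\delta_t=0$ once $tm>d+2g-2$. Therefore
\begin{equation}\label{delta}
2\sum_{t\ge0}\delta_t\le\frac{(d+m)^2}{m}+2g\,\frac{d+2g+m}{m}\le\frac{(d+2g+m)^2}{m}.
\end{equation}

For each $t\le d+2g$ fix a basis of $H^0(C,\cO(tF))$. Its elements $u$ are integral over $\Q[x]$ and satisfy $|u|\ll\max(1,|x|)^t$ on $C(\C)$. By \eqref{zeros}, after multiplying them by a fixed integer, all their values $u(P)$ are algebraic integers of absolute value $\ll T^t$.

Now build a $\Q$-basis of $K_h$ from these values, taking as many as possible for $t=0$, then for $t=1$, and so on. Step $t$ contributes $\delta_{t-1}-\delta_t$ elements, where $\delta_{-1}=d$, and $\sum t(\delta_{t-1}-\delta_t)=\sum_{t\geq 0}\delta_t$. The discriminant of this basis is a nonzero multiple of $\disc K_h$. So \eqref{delta} gives
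\begin{equation}\label{disc}
|\disc K_h|\ll T^{(d+2g+m)^2/m}.
\end{equation}

\subsubsection*{The repetitions}
Fix a field $K$ of degree $d$. Each $h$ in the box with $K_h\cong K$ gives a point $P\in C(K)$. This point determines $Z$, and hence $h$. By \eqref{zeros}, $c\,x(P)$ is an integer of $K$ all of whose conjugates are $\ll T$. Two distinct integers of $K$ differ by at least $1$ in some complex embedding. A comparison of volumes in $K\otimes\mathbb{R}$ then shows that there are $\ll T^d$ such integers, uniformly in $K$. Each value of $x$ comes from at most $m$ points. So $K$ occurs $\ll T^d$ times.

By \eqref{box}, the box yields $\gg T^{d(d-2g-3m)/(2m)}$ nonisomorphic $S_d$-fields satisfying \eqref{gain} and \eqref{disc}. Taking for $T$ a small constant times $X^{m/(d+2g+m)^2}$, we obtain \eqref{theta}.

\section{Rank $r$ families from the fibre products}

\subsection{The independent points}
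The curve $E$ has over $\Q(D_r)$ the points
\[
P_i=(x+c_i,\,y_i),\qquad i=1,\dots,r.
\]
They are nonconstant, hence of infinite order. The automorphism changing the sign of $y_i$ sends $P_i$ to $-P_i$, and it fixes the other points and $E(\Q)$. So $\sum n_iP_i\in E(\Q)$ implies $2n_iP_i=0$ for every $i$. This shows that $\rho(D_r)\ge r$.

Since $f$ is monic, the substitution $x=t^{-2}$ embeds $\Q(D_r)$ in $\Q((t))$. So $D_r$ has a rational point, and Section 3 applies with $m=2^r$ and with the genus \eqref{genusD}.

\subsection{Rank $2$}
For $r=2$ we have $g=m=4$, and the exponent in \eqref{theta} is $d(d-20)/(2(d+12)^2)$. It exceeds $1/4$ exactly when $d^2-64d-144>0$, that is, for $d\ge67$. This proves (C).

\section{Rank $d^{1/3}$ families from the modular curves}

\subsection{The independent points}\label{points}
\emph{We have $\rho(C_p)\ge(p+3)/2$.}

By the modularity theorem \cite{BCDT} there is a nonconstant morphism $\varphi\colon X_0(N)\to E$ over $\Q$. In the notation of subsection \ref{modelC}, let $k_0$ be the fixed field of $B\times\GL_2(\F_p)$ and $k_1$ the fixed field of $B\times\{\text{scalars}\}$. Then $k_1/k_0$ is Galois with group $\PGL_2(\F_p)$, and $\Q(C_p)$ is the subfield of $k_1$ fixed by $\sigma=\operatorname{diag}(1,-1)$.

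The cyclic subgroup $G=\langle pe_1\rangle$ of $\cE$, of order $N$, is defined over $k_0$. The pair $(\cE,G)$ is thus a nonconstant point of $X_0(N)(k_0)$, and its image under $\varphi$ is a nonconstant point of $E(k_0)$. Hence
\begin{equation}\label{k0}
\rk E(k_0)\ge\rk E(\Q)+1 .
\end{equation}
Each of the $p+1$ subgroups $L\subset\cE[p]$ of order $p$ is defined over $k_1$, so we have points
\[
P_L=\varphi\bigl(\cE/L,\,(G+L)/L\bigr)\in E(k_1).
\]
They satisfy $\gamma P_L=P_{\gamma L}$ for $\gamma\in\PGL_2(\F_p)$.

Let $V$ be the space of formal sums $\sum n_L[L]$ with $n_L\in\Q$ and $\sum n_L=0$. The group $\PGL_2(\F_p)$ is doubly transitive on the subgroups $L$, so $V$ is an irreducible representation of dimension $p$. We have an equivariant map
\[
\Phi\colon V\longrightarrow E(k_1)\otimes\Q,\qquad \sum n_L[L]\longmapsto\sum n_LP_L .
\]

We check that $\Phi\neq0$. Put $j=j(\tau)$, with $\tau$ in a small disc of the upper half plane on which $j\ne0,1728$, and identify $\cE$ with $\C/(\Z+\Z\tau)$. The Galois group is transitive on the bases of $\cE[M]$. So we can embed $\Q(j,\cE[M])$ in the field of meromorphic functions on the disc in such a way that $e_1=1/M$ and $e_2=\tau/M$. Then $G=\langle1/N\rangle$, and for $L=\langle1/p\rangle$ and $L'=\langle\tau/p\rangle$ we get
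\[
P_L=\varphi(p\tau),\qquad P_{L'}=\varphi(\tau/p).
\]
A nonzero invariant differential of $E$ pulls back under $\varphi$ to $f_E(\tau)\,d\tau$, where $f_E$ is a nonzero cusp form. Its pullback under $P_L-P_{L'}$ is
\[
\bigl(p\,f_E(p\tau)-p^{-1}f_E(\tau/p)\bigr)\,d\tau .
\]
If the expansion of $f_E$ in $q=e^{2\pi i\tau}$ begins with $q^s$, $s\ge1$, then the two terms begin with $q^{ps}$ and $q^{s/p}$. So the differential is not zero, and $P_L-P_{L'}$ has infinite order.

Since $V$ is irreducible, $\Phi$ is injective. Its image contains no nonzero invariant vector, so it meets $E(k_0)\otimes\Q$ trivially. The element $\sigma$ fixes two of the subgroups $L$ and exchanges the others in pairs. So it has $(p+3)/2$ orbits, and $\dim V^\sigma=(p+1)/2$. It follows that
\[
\rk E(\Q(C_p))=\dim\,(E(k_1)\otimes\Q)^\sigma\ge\rk E(k_0)+\frac{p+1}2 .
\]
Together with \eqref{k0} this proves the claim.

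\subsection{A divisor of degree $1$}\label{index}
\emph{If $(p-1)/2$ is coprime to $2\psi(N)$, then $C_p$ has a $\Q$-rational divisor of degree $1$.}

It is enough to find two rational divisors of coprime degrees. The first is a cusp. Embed $\Q(j)$ in $\Q((q))$ by $j=q^{-1}+744+\cdots$. Over this field $\cE$ is a quadratic twist of the Tate curve. The $N$-torsion of the Tate curve has the basis $\zeta_N,q^{1/N}$, and its $p$-torsion has the basis $\zeta_p,q^{1/p}$, see \cite[Chapter V]{Si}. Put
\[
R=\Q(\zeta_p+\zeta_p^{-1})((q^{1/p})).
\]
The absolute Galois group of $R$ acts on the first basis by upper triangular matrices and on the second by the matrices $\operatorname{diag}(\pm1,1)$. Since $-1\in H$, it acts on the corresponding basis of $\cE[M]$ through $H$. So $\Q(C_p)$ embeds in $R$ over $\Q(j)$. This gives a closed point of $C_p$ whose residue field is contained in $\Q(\zeta_p+\zeta_p^{-1})$. Its degree divides $(p-1)/2$.

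The second divisor lies over $j=66^3$. The fibre $\cE_0$ of $\cE$ at this value is an elliptic curve over $\Q$ with complex multiplication by $\Z[2i]$, see \cite[Appendix A]{Si}. As $p\equiv3\pmod4$, the group $\cE_0[p]$ is a line over the field $\Z[2i]/(p)=\F_{p^2}$, and Galois acts on it semilinearly. Hence the image of Galois in $\PGL_2(\F_p)$ has order dividing $2(p+1)$.

Outside $j=0,1728,\infty$, the curve $C_p$ is the quotient by $H$ of the finite \'etale scheme of bases of $\cE[M]$. So its fibre over $66^3$ is, as a Galois set,
\[
\{\text{cyclic subgroups of $\cE_0$ of order $N$}\}\times\bigl(\{\text{bases of }\cE_0[p]\}/H_p\bigr).
\]
The first factor has $\psi(N)$ elements. Scalars act trivially on the second, so the length of each Galois orbit in it divides $2(p+1)$. The product of the first factor with one such orbit is a rational divisor whose degree divides $2(p+1)\psi(N)$.

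By hypothesis $(p-1)/2$ is odd, hence coprime to $2(p+1)$, and it is coprime to $\psi(N)$. So the two degrees are coprime.

\subsection{Rank $d^{1/3}$}
Let $p>N$ be a prime with $p\equiv-1\pmod{4\psi(N)}$. Then $p\equiv3\pmod4$ and $(p-1)/2\equiv-1\pmod{2\psi(N)}$. By subsections \ref{points} and \ref{index}, Section 3 applies to $C_p$, and $\rho(C_p)>p/2$. By the prime number theorem for arithmetic progressions, for fixed $0<\alpha<\beta$ and all large $d$ there is such a prime with
\[
\alpha d\le\psi(N)\,p^3\le\beta d .
\]

For (A) take $\alpha=8$ and $\beta=12$. By \eqref{degC} and \eqref{genusC},
\[
2g(C_p)+1<\frac{\psi(N)p^3}{12}\le d,\qquad \rho(C_p)>\frac p2\ge\Bigl(\frac d{\psi(N)}\Bigr)^{1/3}.
\]
So (A) follows from subsection \ref{infinite}.

For (B) take $\alpha=2\varepsilon/3$ and $\beta=8\varepsilon/11$, and use the function $x=j$. Now
\[
6g(C_p)+5m_p<\frac{11}2m_p<\frac{11}4\psi(N)p^3\le2\varepsilon d,\qquad
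\rho(C_p)>\frac p2\ge\Bigl(\frac{\varepsilon d}{12\,\psi(N)}\Bigr)^{1/3}.
\]
In particular $d>2g(C_p)+3m_p$, and the exponent in \eqref{theta} is larger than $1/2-\varepsilon$. This proves (B).

\begin{rem}
For fixed $d$, all but finitely many of our fields satisfy $E(K)_{\rm tors}=E(\Q)_{\rm tors}$. Indeed, a new torsion point would generate $K$, and by Northcott's theorem $E$ has finitely many torsion points of degree $d$. So (A), (B) and (C) also hold with the torsion group required to stay the same.
\end{rem}

\section{Examples of degrees with high rank}

\subsection{The case of the fibre products}
The next table is valid for every elliptic curve over $\Q$. The third column gives the degrees for which we obtain infinitely many $S_d$-fields with the rank growing by at least $r$. The fourth gives those for which the exponent in \eqref{theta} exceeds $1/4$, which means $d^2-8(g+m)d>(2g+m)^2$.
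\[
\begin{array}{cccc}
\toprule
r&g(D_r)&\text{infinitely many}&\theta>1/4\\
\midrule
2&4&d\ge9&d\ge67\\
3&13&d\ge27&d\ge175\\
4&37&d\ge75&d\ge443\\
5&97&d\ge195&d\ge1080\\
\bottomrule
\end{array}
\]

\subsection{The case of the modular curves}
Take $E\colon y^2+y=x^3-x^2$. Here $N=11$, $\psi(N)=12$ and $\nu(N)=2$, so $g(C_p)=1+(p-1)(p^2-1)/2$. The first primes $p\neq 11$ satisfying the condition of subsection \ref{index} give the following values.
\[
\begin{array}{cccc}
\toprule
p&r=(p+3)/2&g(C_p)&\text{infinitely many}\\
\midrule
3&3&9&d\ge19\\
23&13&5809&d\ge11619\\
47&25&50785&d\ge101571\\
59&31&100921&d\ge201843\\
\bottomrule
\end{array}
\]
For $r=25$ the fibre product would require $d>10^9$. The table only illustrates the construction and does not give the least possible degrees. For moderate $r$ the curves $X_0(Nn)$ can do better, and the advantage of $C_p$ over them is asymptotic.

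\end{document}
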